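\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem*{ThA}{Theorem A}
\newtheorem*{ThB}{Theorem B}
\newtheorem*{ThC}{Theorem C}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Not}[Th]{Notation}
\newtheorem{Rem}[Th]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mass}{\mathbf M}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{The Jordan Rectifiability Theorem for Multivariate Mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A continuous curve has finite length if and only if its coordinates have bounded variation. Cesari extended this theorem of Jordan to the Lebesgue area of two-dimensional surfaces, and Federer to $d$-dimensional surfaces whose image has zero $(d+1)$-measure. We show that without this restriction the theorem is false for every $d\ge3$, and that no enlargement of the family of projections repairs it. Namely, there is a continuous map $[0,1]^d\to\R^{d+1}$ of infinite Lebesgue area whose composition with every continuous map into $\R^d$ has zero area. We also find, up to the endpoints, the multivariate Jordan--Wiener spaces $\dot V_p$ in which the theorem survives. The critical exponent is $p=d+1$ for coordinate projections and $p=d^2/(d-1)$ for all orthogonal projections. Below the second exponent the area is given by the Cauchy formula.
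\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main Problem (Motivation)}
Jordan's theorem on rectifiable curves is one of the original reasons for studying bounded variation. In several variables the curve becomes a continuous map $f$ of the cube $Q^d:=[0,1]^d$ into $\R^n$, and length becomes the Lebesgue area $L(f)$. The coordinates become the maps $P_\kappa f:Q^d\to\R^d$, where $P_\kappa$ runs over the $\binom nd$ coordinate projections. The expected generalization of the theorem is the inequality
\begin{equation}\label{J}
L(f)\le\sum_\kappa L(P_\kappa f).
\end{equation}
Since $L(P_\kappa f)\le L(f)$, it would reduce finiteness of area to bounded variation of maps between spaces of equal dimension.

A.~Brudnyi and Yu.~Brudnyi \cite{BB} introduced a scale of multivariate Jordan--Wiener spaces and carried over to it the theorems of Lebesgue, Helly, Luzin and Hardy--Littlewood. Rectifiability appears in their paper only as the origin of Tonelli's variation. Here we decide the validity of \eqref{J}, both for general continuous maps and in the first order spaces $\dot V_p$ of their scale. For $3\le d<n$ the results are as follows.

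\smallskip
\noindent(a) Inequality \eqref{J} is false. A map of infinite area can have all of its images in $\R^d$, linear and nonlinear, of zero area. This happens in $\dot V_p$ for every $p>d^2/(d-1)$; see Theorem \ref{T1}.

\smallskip
\noindent(b) If $p<d^2/(d-1)$, the area of a map of $\dot V_p$ is the average of the variations of its orthogonal projections; see Theorem \ref{T2}.

\smallskip
\noindent(c) Coordinate projections suffice for $p<d+1$ and do not suffice for $p>d+1$; see Theorem \ref{T3}.

\subsection{Historical Remarks}
(a) \emph{Dimension two.} Tonelli \cite{To} characterized the continuous functions whose graphs have finite area. For parametric surfaces, Banach \cite{Ba} proposed to measure the variation of a plane map by the integral of its multiplicity. Ge\"ocze and Rad\'o used topological multiplicities, and Cesari proved \eqref{J} for $d=2$, $n=3$. The books \cite{Ra,Ce} present this theory, including the equality of the Lebesgue and Ge\"ocze areas.

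\smallskip
\noindent(b) \emph{Higher dimensions.} Federer \cite{F1} proved \eqref{J} for $d=2$ and every $n$, and for $d\ge3$ under the hypothesis
\begin{equation}\label{Fed}
\mathcal H^{d+1}(f(Q^d))=0 .
\end{equation}
The same hypothesis underlies the theory developed in \cite{DF,F2}. Related results are due to Gariepy \cite{Ga} and, for Sobolev maps, to Goffman and Ziemer \cite{GZ}. We know of no earlier proof or disproof of \eqref{J} for $d\ge3$ without an additional hypothesis.

\smallskip
\noindent(c) \emph{Sources of the method.} Our examples are self-similar in the manner of Kaufman's singular map \cite{Ka} and the maps of Wenger and Young \cite{WY}. The use of the Hurewicz theorem to replace chains by maps when $d\ge3$ is familiar from White \cite{W1}. The idea of joining up the fibres of a map by thin tubes comes from the construction of dimension-raising monotone maps by Wilson \cite{Wi} and Walsh \cite{Wa}. A related phenomenon in dimension theory is Dranishnikov's counterexample \cite{Dr} to Chogoshvili's conjecture. The proof of Theorem \ref{T2} adapts Federer's current-valued measure \cite{F2}. The H\"older exponent $(d-1)/d$ is known to be critical for integrability of the degree; see \cite{Ol,Zu}.

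\subsection{Basic Definitions}
\begin{Not}
Throughout, $3\le d<n$ and $I:=[0,1]$. Cubes and boxes are closed and parallel to the axes unless stated otherwise. PL means piecewise linear, and $\|\cdot\|$ is the uniform norm. Homology has integer coefficients unless stated otherwise.

By $\mathcal O$ we denote the set of orthogonal projections $P:\R^n\to\R^d$, that is, linear maps with $PP^*=\mathrm{id}$. We put $\xi_P:=P^*(dy_1\wedge\dots\wedge dy_d)$. The rotation invariant measure $dP$ on $\mathcal O$ is normalized by
\begin{equation}\label{norm}
\int_{\mathcal O}|\langle\tau,\xi_P\rangle|\,dP=|\tau|\qquad\text{for simple $d$-vectors }\tau .
\end{equation}
\end{Not}

\subsubsection{Lebesgue area}
For a Lipschitz map $g$ on a cube let $a(g):=\int|\partial_1g\wedge\dots\wedge\partial_dg|\,dx$.

\begin{Def}
The Lebesgue area of a continuous map $f:Q^d\to\R^n$ is
\[
L(f):=\inf\varliminf_{j\to\infty}a(g_j),
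\]
where the infimum is taken over sequences of Lipschitz maps with $\|g_j-f\|\to0$.
\end{Def}

The classical definition uses PL maps $g_j$ and gives the same value. Directly from the definition, $L$ is lower semicontinuous, is superadditive over nonoverlapping subcubes, and does not increase under composition with $1$-Lipschitz maps. It is invariant under homotheties of the domain, and $L(rf)=r^dL(f)$ for $r>0$.

\subsubsection{Variation of a map into $\R^d$}
For continuous $g:Q^d\to\R^d$ and an open set $D\subset Q^d$ put
\[
v(g;D):=\int_{\R^d\setminus g(\partial D)}|\deg(g,D,y)|\,dy .
\]
\begin{Def}
The variation of $g$ is $\var g:=\sup\sum_iv(g;D_i)$, where the supremum is taken over finite families of disjoint open polyhedra $D_i\subset Q^d$.
\end{Def}

In dimension one this is the Jordan variation. By Fatou's lemma $v(\cdot\,;D)$ is lower semicontinuous. Together with the area formula, this gives
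\begin{equation}\label{varL}
\var g\le L(g).
\end{equation}

\subsubsection{Jordan--Wiener spaces}
Let $\osc(f;Q):=\operatorname{diam}f(Q)$.

\begin{Def}
The space $\dot V_p$ consists of the continuous maps $f:Q^d\to\R^n$ with
\[
|f|_{V_p}:=\sup_\pi\Big(\sum_{Q\in\pi}\osc(f;Q)^p\Big)^{1/p}<\infty ,
\]
where $\pi$ runs over finite families of nonoverlapping subcubes of $Q^d$.
\end{Def}

These are the continuous maps whose coordinates belong to the space $\dot V^1_p$ of \cite{BB}. The spaces increase with $p$, and an $\alpha$-H\"older map belongs to $\dot V_p$ for $p\ge d/\alpha$.

\subsection{Outline of the Paper}
The results are stated in Section 2 and proved in the same order in Sections 3--5. The example in Section 5 is a much simpler relative of the one in Section 3. It can be read directly after Section 3.1.

\section{Formulation of the Main Results}

\subsection{Failure of the Rectifiability Theorem}
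\begin{Th}\label{T1}
Let $0<\alpha<(d-1)/d$. There are $\alpha$-H\"older maps $f,f_\infty:Q^d\to\R^n$ such that
\[
0<L(f)<\infty,\qquad L(f_\infty)=\infty,
\]
while
\[
L(\varphi\circ f)=L(\varphi\circ f_\infty)=0\quad\text{for every continuous }\varphi:\R^n\to\R^d .
\]
In particular, such maps exist in $\dot V_p$ for every $p>d^2/(d-1)$.
\end{Th}

The map $f_\infty$ is constant on $\partial Q^d$, so it also gives an example defined on the sphere $S^d$.

\subsection{The Cauchy Formula}
The exponent in Theorem \ref{T1} cannot be improved.

\begin{Th}\label{T2}
If $f\in\dot V_p$ with $p<d^2/(d-1)$, then
\[
L(f)=\int_{\mathcal O}\var(Pf)\,dP=\int_{\mathcal O}L(Pf)\,dP .
\]
In particular, $L(f)<\infty$ if and only if the variations of the orthogonal projections of $f$ are uniformly bounded.
\end{Th}

\subsection{Coordinate Projections}
\begin{Th}\label{T3}
{\rm(a)} If $p<d+1$, then \eqref{J} holds for every $f\in\dot V_p$.

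\noindent{\rm(b)} For every $\alpha<d/(d+1)$ there is an $\alpha$-H\"older map $f:Q^d\to\R^n$ with $L(f)=\infty$ and $L(P_\kappa f)=0$ for all $\kappa$. In particular, \eqref{J} fails in $\dot V_p$ for every $p>d+1$.
\end{Th}

Part (a) is an immediate consequence of Federer's theorem. Part (b) shows that his hypothesis \eqref{Fed} is sharp in this scale.

Two other features of the two-dimensional theory are lost as well. Recall that the Ge\"ocze area is
\[
\mathcal G(f):=\sup\sum_i\Big(\sum_\kappa v(P_\kappa f;D_i)^2\Big)^{1/2},
\]
with the supremum taken as in the definition of $\var$.

\begin{Cor}\label{C1}
{\rm(a)} The Ge\"ocze area differs from the Lebesgue area and is not invariant under rotations of $\R^n$.

\noindent{\rm(b)} There is a lower semicontinuous functional on $C(Q^d;\R^n)$ that equals the elementary area on PL maps, does not increase under composition with $1$-Lipschitz maps, and differs from $L$.
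\end{Cor}

\begin{Rem}
We do not settle the endpoint cases $p=d+1$ and $p=d^2/(d-1)$. Our examples are not injective, and we do not know whether \eqref{J} holds for all embeddings of $Q^d$.
\end{Rem}

\section{Proof of Theorem \ref{T1}}

\subsection{Auxiliary Results}
The first two lemmas are standard. They are the places where $d\ge3$ is needed.

\begin{Lm}\label{ext}
Let $N$ be a compact connected oriented PL $d$-manifold with boundary, and let $X$ be a $(d-2)$-connected polyhedron. A PL map $g:\partial N\to X$ with $g_*[\partial N]=0$ in $H_{d-1}(X)$ has a PL extension $N\to X$.
\end{Lm}
\begin{proof}
The map extends to the $(d-1)$-skeleton of $N$. The remaining obstruction lies in $H^d(N,\partial N;\pi_{d-1}X)\cong\pi_{d-1}X$. Since $d-1\ge2$, the Hurewicz theorem identifies this group with $H_{d-1}(X)$ and the obstruction with $g_*[\partial N]$. Relative simplicial approximation makes the extension PL.
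\end{proof}

We use the lemma when $X$ is the $(d-1)$-skeleton of a box divided into cubes. Such a skeleton is $(d-2)$-connected because the box is contractible.

\begin{Lm}\label{tubes}
Let $N_0$ be a compact connected oriented PL $d$-manifold. Let $a_i,a_i':I^{d-1}\to\partial N_0$ be finitely many PL embeddings with disjoint images, where $a_i$ and $a_i'$ have opposite orientations. Then there are disjoint PL embeddings (tubes) $w_i:I^{d-1}\times I\to N_0$ with
\[
w_i(\cdot,0)=a_i,\qquad w_i(\cdot,1)=a_i',
\]
which meet $\partial N_0$ only at their ends. The closure of their complement is a connected PL manifold.
\end{Lm}
\begin{proof}
Join the centres of the paired discs by arcs. By general position the arcs can be taken disjoint, and they do not separate $N_0$. Thicken them to disjoint regular neighbourhoods that end in the given discs. A product structure on such a neighbourhood that starts with $a_i$ ends with $a_i'$ composed with an orientation preserving PL homeomorphism of $I^{d-1}$. This homeomorphism is PL isotopic to the identity \cite[Ch.~3]{RS}, and the isotopy corrects the product structure.
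\end{proof}

\begin{Lm}\label{hol}
Let $H_1,\dots,H_l$ be disjoint cubes of side $\lambda$ in the interior of a unit cube $H$, and let $s_i:H_i\to H$ be the homotheties. Let $N_0$ be the closure of $H\setminus\bigcup H_i$, and suppose that $\lambda^\alpha=1/M$ with $0<\alpha<1$. Let $\mathcal F$ be a finite family of continuous maps on $H$ such that every $h\in\mathcal F$ is $\alpha$-H\"older on $N_0$ and has on each $H_i$ the form $\mathrm{const}+M^{-1}h'\circ s_i$ with $h'\in\mathcal F$. Then every $h\in\mathcal F$ is $\alpha$-H\"older.
\end{Lm}
\begin{proof}
The inequality $|h(x)-h(y)|\le C|x-y|^\alpha$ holds for $x,y\in N_0$. It also holds for $y\in\partial H$ and arbitrary $x$, because the $H_i$ have positive distance from $\partial H$. By scaling, it holds with the same constant for $x\in H_i$, $y\in\partial H_i$.

If $x$ and $y$ do not lie in one $H_i$, cut the segment $[x,y]$ where it leaves the cubes containing its endpoints. This gives the inequality with constant $3C$. If they lie in one $H_i$, rescale; this does not change the H\"older quotient. After finitely many rescalings, distinct points fall under the previous case.
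\end{proof}

We call a map $Q^d\to\R^d$ \emph{null} if it is a uniform limit of Lipschitz maps with images in $(d-1)$-dimensional polyhedra. Null maps have zero area, and a uniform limit of null maps is null.

\begin{Lm}\label{null}
Let $g:Q^d\to\R^d$ be continuous. Suppose that for every open cube $U\subset\R^d$ and every component $W$ of $g^{-1}(U)$ that misses $\partial Q^d$, we have $\deg(g,W,y)=0$ for $y\in U$. Then $g$ is null.
\end{Lm}
\begin{proof}
By Hopf's extension theorem \cite[Ch.~VIII]{HW}, the map $g:g^{-1}(\partial U)\to\partial U$ extends to a map $g^{-1}(\overline U)\to\partial U$ if the pull-back of the generator of $H^d_c(U)$ vanishes in
\[
H^d_c(g^{-1}(U))=\bigoplus_WH^d_c(W).
\]
If $W$ meets $\partial Q^d$, then $H^d_c(W)=0$. Otherwise $H^d_c(W)=\Z$, and the $W$-component of the pull-back is the degree. So the extension exists.

Apply this to all open cubes of a fine grid. We obtain a map close to $g$ with values in the $(d-1)$-skeleton of the grid, and we approximate it simplicially.
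\end{proof}

\begin{Lm}\label{low}
Let $f:Q^d\to\R^{d+1}$ be continuous, let $\gamma\subset\R^{d+1}$ be a finite union of segments, and let $r>0$. Suppose that $g(Q^d)$ meets $\gamma+\eta$ whenever $g$ is Lipschitz, $\|g-f\|<r$ and $|\eta|<r$. Then $L(f)>0$.
\end{Lm}
\begin{proof}
The map $(x,z)\mapsto g(x)-z$ of $Q^d\times\gamma$ covers a ball of radius $r$. By the area formula, the volume of this ball is at most $a(g)\,\mathcal H^1(\gamma)$.
\end{proof}

\subsection{Construction of the Map}
It suffices to treat $n=d+1$, since the inclusion $\R^{d+1}\subset\R^n$ preserves $L$.

The idea is as follows. The area of $f$ is carried by one unit $d$-cube $e$, which is parametrized on a Cantor set. Arcs on which $f$ is constant join the points of this Cantor set, so that it behaves like a ring of five cubes with a nonorientable gluing. Transport around the ring turns $e$ into $-e$, so every integer degree vanishes. A count modulo $2$ still detects $e$.

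Fix an integer $m\ge2$ and put
\[
M:=m^{d-1},\qquad\lambda:=\frac1{2m^d},\qquad[M]:=\{0,\dots,M-1\}.
\]
The exponent defined by $\lambda^\alpha=1/M$ tends to $(d-1)/d$ as $m\to\infty$, so we may assume that $\alpha$ is this exponent. Let $H:=I^d$. Using the central halves of the cubes of a grid of mesh $m^{-d}$, choose disjoint cubes of side $\lambda$,
\[
D_u\subset\operatorname{int}I^{d-1}\quad(u\in[M]^d),\qquad H_v\subset\operatorname{int}H\quad(v\in[M]^{d+1}).
\]
There is room for them because $M^d=m^{d(d-1)}$ and $M^{d+1}\le m^{d^2}$. Let $s_u:D_u\to I^{d-1}$ and $s_v:H_v\to H$ be the homotheties.

We write $R:=I^{d+1}$ and $e:=I^d\times\{0\}$, and denote by $X_j$ the $(d-1)$-skeleton of the cubical grid of mesh $M^{-j}$ in $\R^{d+1}$. For a $d$-dimensional cube $F\subset\R^{d+1}$, let $\iota_F:I^d\to F$ be the similarity that preserves the order and the direction of the coordinates.

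\subsubsection{The port map}
Outside the cubes $D_u$, fix a PL map of $I^{d-1}$ into the edges of the grid of mesh $1/M$ in $I^d$. We require it to equal $0$ on $\partial I^{d-1}$ and $u/M$ on $\partial D_u$. To obtain one, run along a path of edges in a collar of each $D_u$.

Put $k_0:=0$. Let $k_{j+1}$ be the fixed map outside the $D_u$, and let
\[
k_{j+1}:=\frac{u+k_j\circ s_u}M\quad\text{on }D_u .
\]
The maps $k_j$ are PL, vanish on $\partial I^{d-1}$, and take values in the edges of the grid of mesh $M^{-j}$. They converge uniformly to a map $k:I^{d-1}\to I^d$, which is $\alpha$-H\"older by Lemma \ref{hol}.

A sequence of digits $u_1,u_2,\ldots\in[M]^d$ determines a nested sequence of cubes in $I^{d-1}$, and hence a point $z$. At this point $k(z)=\sum_lu_lM^{-l}$.

\subsubsection{Hubs}
For every facet $F$ of $R$ choose two PL embeddings
\[
a_{F,+},\,a_{F,-}:I^{d-1}\to\partial H
\]
of opposite orientations, all with disjoint images. We call them the \emph{ports over} $F$, and we call the cube $H$ with these ports a \emph{hub}.

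For $\varepsilon\in\{0,1\}$ choose a PL map $b_\varepsilon:\partial H\to X_0\cap R$ that equals $\iota_F(0)$ on the ports over $F$ and has homology class $\varepsilon\,\partial e$. Define $b_{\varepsilon,j}$ to be $b_\varepsilon$ outside the ports, and put
\[
b_{\varepsilon,j}(a_{F,\pm}(z)):=\iota_F(k_j(z)).
\]
Thus $b_{\varepsilon,0}=b_\varepsilon$. The class of $b_{\varepsilon,j}$ in $H_{d-1}(X_j)$ is again $\varepsilon\,\partial e$, because $k_j$ has one-dimensional image.

Each $H_v$ is a copy of the hub, with ports $s_v^{-1}\circ a_{F,\pm}$ lying over the facet $(v+F)/M$ of the cube $(v+R)/M$. The ports of $H$ contain the \emph{subports} $a_{F,\pm}\circ s_u^{-1}$, which lie over $\iota_F((u+I^d)/M)$.

Consequently, over every $d$-face $G$ of the grid of mesh $1/M$ in $R$ there lie exactly two pairs of discs. If $G\not\subset\partial R$, they are ports of the two adjacent $H_v$. If $G\subset\partial R$, one pair consists of ports of some $H_v$ and the other of subports. The two discs in each pair have opposite orientations. By Lemma \ref{tubes}, applied to $N_0:=H\setminus\bigcup\operatorname{int}H_v$, we can join the first pair to the second by two tubes, for all $G$ simultaneously. We say that these tubes lie over $G$. Let $N$ be the closure of the complement of the tubes in $N_0$.

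We now define PL maps $h_{\varepsilon,j}:H\to R$ with boundary values $b_{\varepsilon,j}$. By Lemma \ref{ext}, $b_0$ extends to a map $h_{0,0}:H\to X_0\cap R$. By the same lemma, $b_1$ has an extension $h_{1,0}$ that maps a small interior cube homothetically onto $e$ and the rest of $H$ into $X_0\cap R$.

Put $\varepsilon(v):=\varepsilon$ if $v_{d+1}=0$, and $\varepsilon(v):=0$ otherwise. Prescribe
\begin{equation}\label{rec}
\begin{aligned}
h_{\varepsilon,j+1}&:=\big(v+h_{\varepsilon(v),j}\circ s_v\big)/M&&\text{on }H_v,\\
h_{\varepsilon,j+1}(w(z,t))&:=\iota_G(k_j(z))&&\text{on a tube $w$ over }G,\\
h_{\varepsilon,j+1}&:=b_{\varepsilon,j+1}&&\text{on }\partial H .
\end{aligned}
\end{equation}
These formulas agree at the ends of the tubes. On $\partial N$ they give a PL map into $X_1\cap R$ that does not depend on $j$.

To compute its homology class, take $j=0$. Then every tube is mapped to a point, so the class is
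\[
\varepsilon\,\partial e-\sum_v\varepsilon(v)\,\partial\Big(\frac{v+e}M\Big)=0 .
\]
By Lemma \ref{ext} the map extends to a PL map $N\to X_1\cap R$. We use this one extension for all $j$, which completes the definition of $h_{\varepsilon,j+1}$.

By \eqref{rec}, the maps $h_{\varepsilon,j}$ converge uniformly to maps $h_\varepsilon$, which satisfy \eqref{rec} with $k$ in place of $k_j$. They are PL on $N$ and $\alpha$-H\"older on the tubes. Hence they are $\alpha$-H\"older on the polyhedron $N_0$, and on $H$ by Lemma \ref{hol}.

A sequence of digits $v_1,v_2,\ldots\in[M]^{d+1}$ determines a nested sequence of hubs, and hence a point $x$ with $h_\varepsilon(x)=\sum_lv_lM^{-l}$. These points form a Cantor set $K\subset H$, and $h_\varepsilon(K)=R$.

\subsubsection{The ring}
Let $\mathbf e_i$ be the coordinate vectors of $\R^{d+1}$, and put
\[
R^1=R^5:=R-\mathbf e_d-\mathbf e_{d+1},\qquad R^2:=R-\mathbf e_{d+1},\qquad R^3:=R,\qquad R^4:=R-\mathbf e_d .
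\]
The union of these cubes is a box $\Omega$. Let $F^i:=R^i\cap R^{i+1}$ for $1\le i\le4$, so that $F^2=e$. Let $F^0=F^5$ be a facet of $R^1$ contained in $\partial\Omega$.

Choose five disjoint homothetic copies $H^1,\dots,H^5$ of the hub in the interior of $Q^d$. The ports of $H^i$ are regarded as lying over the facets of $R^i$. We join them by tubes as follows, using Lemma \ref{tubes}.
\begin{itemize}
\item For $1\le i\le5$, the ports of $H^i$ over $F^i$ are joined to the ports of $H^{i+1}$ over $F^i$. Here $H^6:=H^1$.
\item The facets of $R^i$ other than $F^{i-1}$ and $F^i$ are called \emph{free for} $H^i$. The ports of $H^i$ over a free facet are joined to a new pair of ports on $\partial Q^d$, regarded as lying over the same facet.
\end{itemize}
Note that $H^1$ and $H^5$ lie over the same cube. The facet $F^4$ is free for $H^1$, and the facet $F^1$ is free for $H^5$.

Define $f_j$ on $H^3$ as the copy of $h_{1,j}$. On the other $H^i$ define it as the copy of $h_{0,j}$, translated so that it takes values in $R^i$. On a tube $w$ over $F$ put $f_j(w(z,t)):=\iota_F(k_j(z))$. On the rest of $\partial Q^d$ use a fixed PL map $\partial Q^d\to X_0\cap\Omega$ of class $\partial e$ that equals $\iota_F(0)$ on the ports over $F$. As before, Lemma \ref{ext} gives an extension, independent of $j$, that maps the rest of $Q^d$ into $X_0\cap\Omega$.

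The maps $f_j$ converge uniformly to an $\alpha$-H\"older map $f:Q^d\to\Omega$. By induction from \eqref{rec}, they have the following property.
\begin{itemize}
\item[$(*)$] The map $f_j$ takes values in $X_j$ outside $M^{jd}$ small cubes, which it maps homothetically onto the $M^{jd}$ subcubes of $e$ of side $M^{-j}$. Each small cube lies in the corresponding hub of the $j$-th generation inside $H^3$.
\end{itemize}
In particular $a(f_j)=1$, so $L(f)\le1$.

Let $K^i\subset H^i$ be the copy of $K$. Then $f(K^i)=R^i$.

\begin{Lm}\label{conn}
Let $x\in K^i$, let $y:=f(x)$, and let $\Gamma$ be the component of $f^{-1}(y)$ containing $x$.

\noindent{\rm(a)} $\Gamma$ contains every point of $K^i\cap f^{-1}(y)$.

\noindent{\rm(b)} If $y$ lies on a facet free for $H^i$, then $\Gamma$ meets $\partial Q^d$.

\noindent{\rm(c)} If $y\in F^i$, then $\Gamma$ meets $K^{i+1}$. If $y\in F^{i-1}$, then $\Gamma$ meets $K^{i-1}$. Here the indices are taken modulo $5$.
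\end{Lm}
\begin{proof}
First consider a point $x\in K$ with $h_\varepsilon(x)$ on a facet $F$ of $R$. Its digits in the direction normal to $F$ are all $0$ or all $M-1$. Its remaining digits $u_1,u_2,\dots$ determine a point $z\in I^{d-1}$.

The point $a_{F,\pm}(z)$ lies in the subport with index $u_1$. A fibre $w(\{s_{u_1}z\}\times I)$ of a tube joins it to the point with parameter $s_{u_1}z$ in a port of the hub $H_v$ that contains $x$. The same happens inside $H_v$, and so on. These arcs, together with $x$, form a connected set on which $h_\varepsilon$ is constant. Thus $x$ is joined to both points $a_{F,\pm}(z)$ within its fibre.

Continuing along the tube attached to the port gives (b). For (c), continue along the tube and apply the same argument in the hub at its other end.

For (a), two digit expansions of $y$ can be transformed into each other by changing the expansion of one coordinate at a time. Two expansions that differ in one coordinate give points in adjacent subhubs of a common hub. These points lie over the common facet and have the same digits tangent to it. The argument for (c) joins them.
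\end{proof}

\subsection{All Projections Are Null}
We show that $g:=\varphi\circ f$ is null for every continuous $\varphi:\R^{d+1}\to\R^d$. By uniform approximation we may assume that $\varphi$ is smooth.

Let $U$ and $W$ be as in Lemma \ref{null}, and put $E^i:=f(K^i\cap W)$. The set $K^i\cap W$ is open and closed in $K^i\cap g^{-1}(U)$. By Lemma \ref{conn}(a) it is a union of fibres of $f|_{K^i}$. Since $f:K^i\to R^i$ is a continuous surjection of compact spaces, $E^i$ is open and closed in $R^i\cap\varphi^{-1}(U)$. By Lemma \ref{conn}(b),(c), the set $E^i$ misses the facets free for $H^i$, and
\begin{equation}\label{match}
E^i\cap F^i=E^{i+1}\cap F^i\qquad(i\bmod5).
\end{equation}

Choose $y\in U$ outside the null set $\bigcup_j\varphi(X_j)$. By Sard's theorem we may also take $y$ to be a regular value of $\varphi$ and of its restrictions to all facets of the cubes $R^i$. Then $\varphi^{-1}(y)$ is an oriented curve. The set
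\[
\Sigma^i:=E^i\cap\varphi^{-1}(y)
\]
is a compact oriented one-manifold whose boundary lies in $F^{i-1}\cup F^i$.

Let $n_i$ be the algebraic number of times that $\Sigma^i$ leaves $R^i$ through $F^i$. It equals the algebraic number of times that $\Sigma^i$ enters $R^i$ through $F^{i-1}$. For $1\le i\le4$, leaving $R^i$ through $F^i$ means entering $R^{i+1}$, so \eqref{match} gives $n_{i+1}=n_i$. On the other hand, leaving $R^5$ through $F^5$ means \emph{leaving} $R^1$ through $F^0$, so \eqref{match} gives $n_1=-n_5$. Hence all $n_i$ vanish.

For large $j$ we have $\deg(g,W,y)=\deg(\varphi\circ f_j,W,y)$. By $(*)$, the solutions of $\varphi(f_j(x))=y$ correspond bijectively to the points $z$ of the finite set $e\cap\varphi^{-1}(y)$. The solution $x_j(z)$ has local degree $\operatorname{sign}\det d(\varphi|_e)(z)$.

As $j\to\infty$, the points $x_j(z)$ converge to a point of $K^3\cap f^{-1}(z)$. Therefore, for large $j$, we have $x_j(z)\in W$ if and only if $z\in E^3$. Up to a sign independent of $z$, the local degree is the sign with which $\varphi^{-1}(y)$ crosses $e=F^2$ at $z$. Thus
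\[
\deg(g,W,y)=\pm n_3=0 .
\]
By Lemma \ref{null}, the map $g$ is null.

\subsection{The Area Is Positive}
We separate the two hubs over $R^1$ by an auxiliary height function. Let $\psi:Q^d\to[-1,1]$ be a PL function that equals $1$ on $H^1$, equals $-1$ on $H^5$, and equals $0$ on $H^2$, $H^3$, $H^4$. We take $\psi$ constant on the tubes that go from these hubs to $\partial Q^d$, and affine in the parameter $t$ on the tubes that join them to each other.

Let $c^i$ be the centre of $R^i$, and let $c^0$ be the reflection of $c^1$ in $F^0$. Put
\[
A:=[c^1,c^2]\cup[c^2,c^3],\qquad B:=[c^3,c^4]\cup[c^4,c^1],\qquad C:=[c^0,c^1],
\]
and $\gamma:=A\cup B\cup C$. In $\R^{d+2}$ consider the $2$-chain modulo $2$
\[
Z:=A\times[-\tfrac12,2]+B\times[-2,\tfrac12]+C\times[-2,2].
\]
Its boundary consists of the horizontal pieces
\[
A\times\{-\tfrac12,2\},\qquad B\times\{-2,\tfrac12\},\qquad C\times\{-2,2\}
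\]
and the vertical pieces
\[
\{c^0\}\times[-2,2],\qquad\{c^1\}\times[-\tfrac12,\tfrac12],\qquad\{c^3\}\times\big([-2,-\tfrac12]\cup[\tfrac12,2]\big).
\]

The set $\gamma$ misses $X_0$, so $f^{-1}(\gamma)$ is contained in the five hubs and their tubes. Inspecting these, we find:
\begin{itemize}
\item on $f^{-1}(A)$ the function $\psi$ takes values in $\{-1\}\cup[0,1]$;
\item on $f^{-1}(B)$ it takes values in $[-1,0]\cup\{1\}$;
\item it equals $\pm1$ on $f^{-1}(c^1)$ and $0$ on $f^{-1}(c^3)$, while $f^{-1}(c^0)$ is empty.
\end{itemize}
Hence the image of $(f,\psi)$ misses $\partial Z$.

A point of $\partial Q^d$ can be mapped into $\gamma$ in only two ways. It may lie in a port joined to $H^5$ over $F^1$; then its image is in $A$ and $\psi=-1$. Or it may lie in a port joined to $H^1$ over $F^4$; then its image is in $B$ and $\psi=1$. In both cases $(f,\psi)$ maps it outside $Z$.

By compactness there is $r>0$ such that both disjointness conditions hold for $(g-\eta,\psi)$ whenever $\|g-f\|<r$ and $|\eta|<r$. The intersection number modulo $2$ of this map with $Z$ is therefore defined, and by homotopy invariance it does not depend on $g$ and $\eta$.

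To compute it, take $g=f_j$ with $j$ large and a small generic $\eta$. Then $\gamma+\eta$ misses $X_j$ and crosses $e$ once, transversally, along $A+\eta$. By $(*)$ the crossing point has one preimage. This preimage lies in $H^3$, where $\psi=0$. So the intersection number is $1$.

It follows that $g(Q^d)$ meets $\gamma+\eta$ for all $g$ and $\eta$ as above. Lemma \ref{low} gives $L(f)>0$.

\subsection{A Map of Infinite Area}
Let $\theta:Q^d\to Q^d$ be a Lipschitz map that vanishes on $\partial Q^d$ and maps an interior subcube homothetically onto $Q^d$. Put $f^*:=f\circ\theta-f(0)$. This map is $\alpha$-H\"older, vanishes on $\partial Q^d$, and satisfies $L(f^*)\ge L(f)$.

For each $l\ge1$ take $2^{ld}$ nonoverlapping cubes of side $c\,2^{-l/\alpha}$. They fill a cube of side $c\,2^{l(1-1/\alpha)}$. These sides are summable, so for small $c$ all the cubes fit into $Q^d$ without overlapping. Let $f_\infty$ be a copy of $2^{-l}f^*$ on each cube of the $l$-th family, and let it be $0$ elsewhere.

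All the copies have the same H\"older constant and vanish on the boundaries of their cubes. Hence $f_\infty$ is $\alpha$-H\"older. Each family contributes at least $L(f)$ to the area, so $L(f_\infty)=\infty$.

Finally, let $\varphi$ be continuous. On each cube, $\varphi\circ f_\infty$ is a copy of $\varphi'\circ f\circ\theta$ for some continuous $\varphi'$, and $\varphi'\circ f$ is null. Its approximants, composed with $\theta$, are constant on the boundary of the cube. After adding a small constant they equal $\varphi(0)$ there. Use such approximants on the first $l$ families and the constant $\varphi(0)$ elsewhere, and let $l\to\infty$. This shows that $\varphi\circ f_\infty$ is null.

Theorem \ref{T1} is proved. \qed

\section{Proof of Theorem \ref{T2}}

\subsection{Auxiliary Results}
We use the terminology of \cite{F3} for currents, and $\mass$ denotes mass. Two theorems of White are needed.

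\begin{ThA}[\cite{W2}]
A real flat $d$-chain of finite mass in $\R^n$ is rectifiable if, for each coordinate projection onto $\R^d$, almost all of its slices are sums of point masses.
\end{ThA}

If the point masses have integer weights, the chain has integer multiplicity. Indeed, almost every tangent plane projects injectively under some coordinate projection, and the weights of the corresponding slices are the multiplicities up to sign.

\begin{ThB}[\cite{W1}]
Let $B$ be a $d$-dimensional box with $d\ge3$, and let $g:\partial B\to\R^n$ be Lipschitz. If $T$ is an integral current with $\partial T=g_\#\partial[B]$, then for every $\delta>0$ the map $g$ has a Lipschitz extension to $B$ of area less than $\mass(T)+\delta$.
\end{ThB}

Let $f\in\dot V_p$, where we may assume $d\le p<d^2/(d-1)$. Let $\mathcal D_j$ be the family of dyadic subcubes of $Q^d$ of side $2^{-j}$. In this section $f_j$ denotes the PL interpolant of $f$ on the standard triangulation of $\mathcal D_j$. Put
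\[
\sigma_j(i,t):=\sum\big\{\osc(f;Q)^d:\ Q\in\mathcal D_j,\ Q\cap\{x_i=t\}\ne\emptyset\big\}.
\]
By H\"older's inequality,
\[
\int_0^1\sigma_j(i,t)\,dt=2^{-j}\sum_{Q\in\mathcal D_j}\osc(f;Q)^d\le2^{j(d-1-d^2/p)}|f|_{V_p}^d .
\]
The exponent is negative, so $\sum_j\sigma_j(i,t)<\infty$ for almost all $t$. We call a box $B\subset Q^d$ \emph{good} if each of its facets lies in a hyperplane $\{x_i=t\}$ for which this sum is finite.

For a good box $\mathcal H^d(f(\partial B))=0$. Hence, for every $P\in\mathcal O$, the function
\[
d_{P,B}(y):=\deg(Pf,\operatorname{int}B,y)
\]
is defined almost everywhere. It is additive under partitions of $B$ into good boxes.

\begin{Lm}\label{SB}
For a good box $B$ there is an integer rectifiable $d$-current $S_B$ of finite mass with the following properties.

\noindent{\rm(a)} $P_\#S_B=d_{P,B}\,[\R^d]$ for every $P\in\mathcal O$. In particular, $d_{P,B}$ is integrable.

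\noindent{\rm(b)} $\partial S_B-f_{j\#}\partial[B]=\partial Y_j$, where the $Y_j$ are integer rectifiable and $\mass(Y_j)\to0$.
\end{Lm}
\begin{proof}
On $Q\in\mathcal D_j$ the maps $f_j$ and $f_{j+1}$ have Lipschitz constants at most $C2^j\osc(f;Q)$, and they differ by at most $\osc(f;Q)$. The affine homotopy between them on $\partial B$ therefore gives an integral current $A_j$ with
\[
\partial A_j=f_{j+1\#}\partial[B]-f_{j\#}\partial[B],\qquad\mass(A_j)\le C\sum\sigma_j(i,t).
\]
The last sum is over the $2d$ hyperplanes that bound $B$. Thus $\sum_j\mass(A_j)<\infty$. Put
\[
S_B:=f_{0\#}[B]+\sum_{l\ge0}A_l,\qquad Y_j:=\sum_{l\ge j}A_l .
\]
Then (b) holds.

The compactly supported currents $P_\#(S_B-Y_j)$ and $(Pf_j)_\#[B]$ in $\R^d$ have the same boundary, so they coincide. Hence the functions $\deg(Pf_j,\operatorname{int}B,\cdot)$ converge in $L_1$ to the density of $P_\#S_B$. They also converge to $d_{P,B}$ outside the null set $Pf(\partial B)$. This gives (a).
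\end{proof}

\subsection{Proof of Theorem \ref{T2}}
Put $\mathcal I:=\int_{\mathcal O}\var(Pf)\,dP$. The integrand is lower semicontinuous in $P$, hence measurable, and the same is true of $L(Pf)$. By \eqref{norm}, every Lipschitz map $g$ satisfies $\int a(Pg)\,dP=a(g)$. So \eqref{varL} and Fatou's lemma give
\[
\mathcal I\le\int_{\mathcal O}L(Pf)\,dP\le L(f).
\]
It remains to prove that $L(f)\le\mathcal I$, and we may assume that $\mathcal I<\infty$.

\begin{Lm}\label{TB}
For every good box $B$ there is an integer rectifiable current $T_B$ with $\partial T_B=\partial S_B$, such that
\[
\sum_B\mass(T_B)\le\mathcal I
\]
for every finite family of nonoverlapping good boxes.
\end{Lm}
\begin{proof}
\emph{Definition of $T_B$.} Define a $d$-vector $\mu(B)$ by $\langle\mu(B),\xi\rangle:=S_B(\xi)$ for constant $d$-covectors $\xi$. By Lemma \ref{SB}(a),
\[
\langle\mu(B),\xi_P\rangle=\int d_{P,B}\,dy .
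\]
The covectors $\xi_P$ span the space of all $d$-covectors. Hence $\mu$ is additive, and the left-hand side of \eqref{norm} is a norm on the space of all $d$-vectors. It follows that $\sum|\mu(B')|\le C\mathcal I$ for nonoverlapping good boxes $B'$.

Let $\pi_l$ be successively refined partitions of $B$ into good boxes, with mesh tending to $0$. Choose points $x_{B'}\in B'$. For a continuous $d$-form $\omega$ put
\[
T_B(\omega):=\lim_{l\to\infty}\sum_{B'\in\pi_l}\big\langle\mu(B'),\omega(f(x_{B'}))\big\rangle .
\]
The limit exists by additivity and uniform continuity. It defines a compactly supported current of finite mass.

\emph{Disintegration.} Let $P$ satisfy $\var(Pf)<\infty$; this holds for almost all $P$. Put
\[
\nu^l_y:=\sum_{B'\in\pi_l}d_{P,B'}(y)\,\delta_{f(x_{B'})},\qquad m_B(y):=\sup_l\sum_{B'\in\pi_l}|d_{P,B'}(y)| .
\]
The sums defining $m_B$ are nondecreasing in $l$ for almost all $y$. Therefore, for nonoverlapping good boxes,
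\begin{equation}\label{mB}
\sum_B\int m_B\,dy\le\var(Pf).
\end{equation}

For almost all $y$ we have $m_B(y)<\infty$. By additivity of the degree, the measures $\nu_y^l$ then converge weakly to a measure $\nu_y$. This measure is a finite integer combination of point masses, of total variation at most $m_B(y)$. It is supported in $P^{-1}(y)$, because $d_{P,B'}(y)\ne0$ implies $y\in Pf(B')$. Also $\nu_y(1)=d_{P,B}(y)$. By dominated convergence,
\begin{equation}\label{dis}
T_B(\chi\,\xi_P)=\int\nu_y(\chi)\,dy\qquad\text{for }\chi\in C(\R^n).
\end{equation}

\emph{The boundary.} Taking in \e{}\eqref{dis} functions $\chi$ that factor through $P$, we obtain $P_\#T_B=P_\#S_B$. This holds for almost all $P$, and hence by continuity for all $P$.

Let $\zeta\in\R^n$, and let $\eta$ be a simple constant $(d-1)$-covector. The form $e^{i\langle\zeta,\cdot\rangle}\eta$ depends on at most $d$ linear coordinates, so it is a pull-back under some $P\in\mathcal O$. Thus $\partial(T_B-S_B)$ vanishes on it. By uniqueness for the Fourier transform, $\partial T_B=\partial S_B$.

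\emph{Rectifiability and mass.} The current $T_B-S_B$ is a cycle of finite mass, hence normal. So $T_B$ is a flat chain of finite mass. Formula \eqref{dis} and the support property of $\nu_y$ show that the measures $\nu_y$ are its slices by $P$; see \cite[4.3.1--4.3.2]{F3}.

For almost every orthonormal basis of $\R^n$, all the coordinate projections $P$ satisfy $\var(Pf)<\infty$. Applying Theorem A in such a basis, we see that $T_B$ is integer rectifiable. Its orienting vector is therefore simple almost everywhere. Now \eqref{norm}, \eqref{dis} and \eqref{mB} give
\[
\sum_B\mass(T_B)=\int_{\mathcal O}\sum_B\mass(T_B\llcorner\xi_P)\,dP\le\int_{\mathcal O}\var(Pf)\,dP=\mathcal I .\qedhere
\]
\end{proof}

Choose a good box $B_0$ whose vertices are close to those of $Q^d$, and partition it into small good boxes $B$. By Lemmas \ref{SB} and \ref{TB}, the current $T_B-Y_j$ is integral and has boundary $f_{j\#}\partial[B]$. Its mass is at most $\mass(T_B)+o(1)$ as $j\to\infty$.

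By Theorem B, the map $f_j|_{\partial B}$ has a Lipschitz extension to $B$ of area at most $\mass(T_B)+o(1)$. Compose this extension with the nearest point projection onto the convex hull of $f_j(\partial B)$. This does not increase its area or change its boundary values.

The resulting maps fit together to form a Lipschitz map on $B_0$ of area at most $\mathcal I+o(1)$. It is uniformly close to $f$ when the boxes are small and $j$ is large. Finally, compose it with the natural affine map $Q^d\to B_0$. We obtain Lipschitz maps arbitrarily close to $f$, with areas at most $\mathcal I+\delta$ for any given $\delta>0$. Hence $L(f)\le\mathcal I$, and Theorem \ref{T2} is proved. \qed

\section{Proofs of Theorem \ref{T3} and Corollary \ref{C1}}

\subsection{Proof of Theorem \ref{T3}}
(a) We use the following result.

\begin{ThC}[Federer \cite{F1}]
If $f:Q^d\to\R^n$ is continuous and $\mathcal H^{d+1}(f(Q^d))=0$, then \eqref{J} holds.
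\end{ThC}

For $f\in\dot V_p$ with $p<d+1$ we have
\[
\sum_{Q\in\mathcal D_j}\osc(f;Q)^{d+1}\le|f|_{V_p}^p\max_{Q\in\mathcal D_j}\osc(f;Q)^{d+1-p}\longrightarrow0 .
\]
So Theorem C applies.

\smallskip
(b) It suffices to treat $n=d+1$. Indeed, the coordinate projections of a larger space restrict to $\R^{d+1}$ either as coordinate projections or as maps of rank less than $d$.

We keep the notation $H$, $R$, $e$, $X_j$, $s_v$ of Section 3.2, but now take
\[
M:=m^d,\qquad\lambda:=\frac1{2m^{d+1}} .
\]
The interior of $H$ contains $M^{d+1}$ disjoint cubes $H_v$, $v\in[M]^{d+1}$, of side $\lambda$. The exponent defined by $\lambda^\alpha=1/M$ tends to $d/(d+1)$ as $m\to\infty$.

Let $\Delta:=(e+\mathbf e_{d+1})-e$ be the difference of the top and bottom facets of $R$. Telescoping in the last coordinate gives
\begin{equation}\label{tel}
\Delta=\sum_{v\in[M]^{d+1}}\frac{v+\Delta}M .
\end{equation}
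Choose a PL map $b:\partial H\to X_0\cap R$ of class $\partial\Delta$, and let $N:=H\setminus\bigcup\operatorname{int}H_v$. Consider the map on $\partial N$ that equals $b$ on $\partial H$ and $(v+b\circ s_v)/M$ on $\partial H_v$. By \eqref{tel} it is null-homologous in $X_1\cap R$. By Lemma \ref{ext} it has a PL extension $g:N\to X_1\cap R$.

By the contraction principle there is a unique continuous map $f:H\to R$ with
\[
f=g\ \text{ on }N,\qquad f=\frac{v+f\circ s_v}M\ \text{ on }H_v .
\]
It is $\alpha$-H\"older by Lemma \ref{hol}.

Let $P$ be a coordinate projection $\R^{d+1}\to\R^d$. It maps $X_0\cap R$ into $\partial I^d$, and $P_\#\Delta=0$. By Lemma \ref{ext}, the map $Pb$ has a PL extension $g_0:H\to\partial I^d$. Put $g_{j+1}:=Pg$ on $N$ and $g_{j+1}:=(Pv+g_j\circ s_v)/M$ on $H_v$. These PL maps have $(d-1)$-dimensional images and converge uniformly to $Pf$. So $L(Pf)=0$.

Now let $\gamma$ be a closed polygon that enters $R$ through the centre of $e$, passes through the centre of $R$, leaves through the centre of a lateral facet, and closes up outside $R$. It misses $X_0\cap R$ and has linking number $\pm1$ with $\partial\Delta$, hence with $f|_{\partial H}=b$. This linking number is unchanged by small perturbations of $f$ and small translations of $\gamma$. So $L(f)>0$ by Lemma \ref{low}. By superadditivity and self-similarity,
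\[
L(f)\ge M^{d+1}M^{-d}L(f)=M\,L(f).
\]
Hence $L(f)=\infty$. Theorem \ref{T3} is proved. \qed

\subsection{Proof of Corollary \ref{C1}}
(a) Choose $p$ with $d+1<p<d^2/(d-1)$, and let $f\in\dot V_p$ be given by Theorem \ref{T3}(b). By \eqref{varL} we have $\mathcal G(f)=0$, while $L(f)=\infty$. By Theorem \ref{T2}, $\var(Pf)>0$ for some $P\in\mathcal O$. After a rotation of $\R^n$ this $P$ becomes a coordinate projection, so the rotated map has positive Ge\"ocze area.

\smallskip
(b) Put
\[
\mathcal K(f):=\sup\sum_iv(\varphi_i\circ f;D_i),
\]
where the $D_i$ are finitely many disjoint open polyhedra in $Q^d$ and the maps $\varphi_i:\R^n\to\R^d$ are $1$-Lipschitz. This functional is lower semicontinuous and does not increase under composition with $1$-Lipschitz maps.

Let $f$ be PL. The area formula gives $\mathcal K(f)\le a(f)$. Equality is attained by taking the $D_i$ to be simplices on which $f$ is affine, and the $\varphi_i$ to be the orthogonal projections onto $d$-planes containing their images.

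For the map $f_\infty$ of Theorem \ref{T1}, inequality \eqref{varL} gives $\mathcal K(f_\infty)=0$, whereas $L(f_\infty)=\infty$. \qed

\end{document}
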